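\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{enumitem}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\ba}{\mathbf{a}}
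\newcommand{\bH}{\mathbf{H}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\hX}{\widehat X}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pl}{Pl}

\begin{document}

\title[Pairs of quadrics in seven variables]{Pairs of quadrics in seven variables\\ over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An asymptotic formula with a power saving is proved for the number of $K$-rational points of bounded height on a split non-singular intersection of two quadrics in $\PP^6_K$, outside its $64$ planes, for any number field $K$. Hence every non-singular intersection of two quadrics in $\PP^6$ satisfies the Manin--Peyre conjecture after a finite extension of the ground field.
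\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Fix a number field $K$ of degree $d$, and consider quadratic forms $Q_1,Q_2$ over $\cO_K$ for which
\[
X=\{Q_1=Q_2=0\}\subset\PP^{n-1}_K
\]
is non-singular of codimension two. The number of integral zeros of size $P$ is expected to be asymptotic to $P^{d(n-4)}$ times a product of local densities. For $n\geqslant14$ this follows from the work of Birch~\cite{Bir} and Skinner~\cite{Ski}. Munshi~\cite{Mun} reached $n\geqslant11$ over $\QQ$, and Molla~\cite{Mol} has recently obtained the same range over every number field. Over $\QQ$ the range was lowered to $n\geqslant10$ by Li, Rydin Myerson and Vishe~\cite{LRV}, and to $n\geqslant9$ by Kim and Yeon~\cite{KY}.

All of these results use the circle method, in which the exponential sums have typical size $P^{dn/2}$. This paper concerns $n=7$, where that size exceeds the expected main term by a factor $P^{d/2}$. A second difficulty is that $X$ now contains $64$ planes over $\bar K$, and a plane defined over $K$ contributes as much as the main term. We know of no earlier unconditional asymptotic formula for any non-singular $X\subset\PP^6$.

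\subsection{The result}
From now on $n=7$. We call $X$ \emph{split} if the determinant of the pencil $s_1Q_1+s_2Q_2$ is a product of linear forms over $K$ and $X$ contains a plane defined over $K$. Every $X$ becomes split over a finite extension of $K$.

Let $X^\circ$ be the complement of the planes in $X$. Let $\hX$ be the affine cone over $X$ with its vertex removed, and let $\omega$ be the Leray form $dx/(dQ_1\,dQ_2)$ on $\hX$. Put $V=K\otimes_\QQ\mathbb R$. For a smooth compactly supported function $W$ on $\prod_{\nu\mid\infty}(K_\nu^7\setminus\{0\})\subset V^7$, put
\[
N(P)=\sum_{\substack{x\in\cO_K^7\setminus\{0\}\\ [x]\in X^\circ}}W(x/P).
\]
The singular integral and the singular series are
\[
\sigma_\infty=\int_{\hX(V)}W\,|\omega|,\qquad
\mathfrak S_K=\prod_\fp\int_{\hX(K_\fp)\cap\cO_\fp^7}|\omega|,
\]
formed with Lebesgue measure at the infinite places and with $\cO_\fp$ of measure $1$.

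\begin{theorem}\label{thm:main}
Let $K$ have $r_2$ complex places and absolute discriminant $D_K$, and let $X\subset\PP^6_K$ be non-singular and split. There is $\eta=\eta(K)>0$ such that
\[
N(P)=\Bigl(\frac{2^{r_2}}{\sqrt{D_K}}\Bigr)^{5}\mathfrak S_K\,\sigma_\infty\,P^{3d}+O\bigl(P^{d(3-\eta)}\bigr).
\]
The product $\mathfrak S_K$ converges absolutely and is positive.
\end{theorem}

This is the formula of~\cite[Theorem~1.1]{Mol} at $n=7$, with the planes removed. Let $H$ be the height on $\PP^6(K)$ relative to $K$, with Euclidean norms at infinity.

\begin{corollary}\label{cor:manin}
Let $X\subset\PP^6$ be any non-singular complete intersection of two quadrics over a number field $k$. There is a finite extension $k'/k$ such that, for every number field $K\supseteq k'$,
\[
\#\{x\in X^\circ(K):H(x)\leqslant B\}=c_KB^3+O(B^{3-\eta'})
\]
for some $\eta'>0$, where $c_K>0$ is the constant predicted by Peyre~\textup{\cite{Pey}}.
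\end{corollary}

Both statements come from an adelic one. Let $\Ad=V\times\Ad_f$ be the ring of adeles of $K$. Positive real numbers act on adelic points through the archimedean components only. A \emph{test function} on $\hX(\Ad)$ is a finite sum of products $\Phi_\infty\Phi_f$ of compactly supported functions, with $\Phi_\infty$ smooth and $\Phi_f$ locally constant.

\begin{theorem}\label{thm:adelic}
Let $X$ be split. There is $\eta=\eta(K)>0$ such that, for every test function $\Phi$ and all $P\geqslant1$,
\[
N_\Phi(P):=\sum_{\substack{x\in\hX(K)\\ [x]\in X^\circ}}\Phi(x/P)=P^{3d}\int_{\hX(\Ad)}\Phi+O\bigl(P^{d(3-\eta)}\bigr),
\]
where the integral is taken with respect to the Tamagawa measure of $\omega$.
\end{theorem}

The splitting hypothesis is essential to our argument. We prove nothing about $X(K)$ when $X$ is not split over $K$, and nothing for $n\leqslant6$. The exponent $\eta$ is very small, and we have not computed it.

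\subsection{From points to lattices}
We do not use the circle method. Each of the seven singular quadrics in the pencil is a cone over a Grassmannian. So a point $x\in\hX$ determines seven two-dimensional subspaces $L_i(x)\subset K^4$. If $x$ has size $P$, the integral vectors of $L_i(x)$ typically have a basis of size $P^{1/2}$. We may therefore count, in place of $x$, the tuples $(x,a_1,\dots,a_7)$ with $a_i\in L_i(x)$ slightly longer than $P^{1/2}$.

The main point is Theorem~\ref{thm:param}. Outside codimension two, the variety of these tuples is the quotient of $(K^4)^7$ by a nine-dimensional subgroup $\bH\subset\mathrm{Sp}_4^7$. Moreover the dilation $(x,a_i)\mapsto(Px,P^{1/2}a_i)$ is induced by an element of $\mathrm{Sp}_4^7$. The counting function thus becomes an average, over an expanding orbit of $\bH$, of the number of short vectors in seven symplectic lattices. Any power saving in the equidistribution of this orbit gives a power saving in the count. The planes are cut off by a truncation in the cusp.

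\subsection{Organisation and conventions}
Section~\ref{sec:prelim} contains preliminaries, and Section~\ref{sec:upper} proves upper bounds by covering $X$ with conics. Section~\ref{sec:bundles} constructs the parametrisation, and Section~\ref{sec:equi} proves the equidistribution statement. The two are combined in Section~\ref{sec:count}, and the main results are deduced in Section~\ref{sec:proofs}.

The relation between intersections of two quadrics and bundles on curves goes back to Desale and Ramanan~\cite{DR}; see Ramanan~\cite{Ram} for orthogonal bundles and Casagrande~\cite{Cas} for even-dimensional $X$. Proposition~\ref{prop:moduli} is an elementary result of this kind. Lifting a counting problem to a torsor is the method of Salberger~\cite{Sal} and Peyre. In \S\ref{sec:models} we adapt Langton's semistable reduction~\cite{Lan}, using Kneser's neighbours. Van der Corput's inequality is combined with mixing in Section~\ref{sec:equi} as in the work of Venkatesh~\cite{Ven}. The external results that we need are stated where they are used.

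\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We put $B=P^d$. Implied constants may depend on $K$, $X$, $\eps$ and the fixed weights, and $\eps>0$ is arbitrarily small and may change from line to line. The absolute values $|\cdot|_\nu$ are normalised so that the product formula holds. On $K_\nu^m$ let $\|\cdot\|_\nu$ be the maximum norm, the Euclidean norm or the square of the Hermitian norm, according as $\nu$ is finite, real or complex. Subspaces and quotients carry the induced norms. For an adelic vector put $\|y\|=\prod_\nu\|y\|_\nu$. The height of $y\in K^m\setminus\{0\}$ is $H(y)=\|y\|$, and the height of a subspace is that of its Pl\"ucker vector. Adelic measures are Tamagawa measures.

A \emph{body} in $\Ad^m$ is a product of lattices at the finite places, almost all equal to $\cO_\fp^m$, and of unit balls of norms at the infinite places. We use the following standard consequences of Minkowski's theorems; see~\cite{BV}.
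\begin{enumerate}[label=(M\arabic*)]
\item If the rational points of a body span a subspace $M$, their number is at most a constant times the volume of the intersection of the body with $M\otimes\Ad$. In particular that volume is $\gg1$.
\item The points of $\PP(M)$ of height at most $U$ have representatives in a product of balls whose volume is $\asymp U^{\dim M}/H(M)$.
\item If $\dim M=2$, then $\PP(M)$ has a point of height $O(H(M)^{1/2})$, and it has $O(1+U^2/H(M))$ points of height at most $U$.
\end{enumerate}

\subsection{The geometry of the pencil}\label{sec:pencil}
Let $X$ be split. After linear changes of the variables and of the pencil, we may assume that
\[
Q_1=\sum_{i=1}^7\frac{\delta_ix_i^2}{f'(\theta_i)},\qquad Q_2=\sum_{i=1}^7\frac{\delta_i\theta_ix_i^2}{f'(\theta_i)},\qquad f(t)=\prod_{i=1}^7(t-\theta_i),
\]
with distinct $\theta_i\in\cO_K$ and with $\delta_i\in K^\times$. There are exactly $64$ planes on $X$ over $\bar K$, by Reid~\cite{Rei}. They are given by $x_i=\pm h(\theta_i)/\sqrt{\delta_i}$ with $\deg h\leqslant2$, one for each choice of signs up to a common sign. If one of them is Galois stable, every $\delta_i/\delta_j$ is a square in $K$. After rescaling we may therefore take all $\delta_i=1$. These changes multiply $\omega$ by an element of $K^\times$, so they do not affect Theorem~\ref{thm:adelic}. We write
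\begin{equation}\label{eq:pencil}
\ip{y,y}=tQ_1(y)-Q_2(y)=\sum_{i=1}^7\frac{(t-\theta_i)y_i^2}{f'(\theta_i)}.
\end{equation}

At $t=\theta_i$ the radical of this form is spanned by the basis vector $e_i$. The form induced on $K^7/Ke_i$ is non-degenerate, and it is hyperbolic because $X$ contains a $K$-plane. So we can identify $K^7/Ke_i$ with $\bigwedge^2K^4$ in such a way that the form becomes a multiple of $y\wedge y$. The two families of maximal isotropic subspaces are
\[
\Lambda_a=a\wedge K^4\quad(0\neq a\in K^4),\qquad \textstyle\bigwedge^2\ker u\quad(0\neq u\in(K^4)^*).
\]
Changing the identification by a reflection interchanges the families. We shall fix this choice in \S\ref{sec:param}.

For $x\in\hX$ let $x^{(i)}$ be its image in $\bigwedge^2K^4$. It is non-zero, and $H(x^{(i)})\asymp H(x)$. Put
\[
L_i(x)=\{a\in K^4:a\wedge x^{(i)}=0\}.
\]
This space and its annihilator $L_i(x)^\perp$ have dimension $2$ and height $\asymp H(x)$. An area form on $L_i(x)$ is defined by $a\wedge a'=[a,a']_x\,x^{(i)}$. The two-dimensional totally isotropic subspaces of $\bigwedge^2K^4$ are the spaces $\ell_{a,u}=a\wedge\ker u$ with $u(a)=0$. We have $x^{(i)}\in\ell_{a,u}$ if and only if $a\in L_i(x)$ and $u\in L_i(x)^\perp$. Finally,
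\begin{equation}\label{eq:heights}
H(\Lambda_a)\asymp H(a)^2,\qquad H(\ell_{a,u})\asymp H(a)H(u).
\end{equation}

\subsection{Counting lemmas}
Let $q$ be a quadratic form on a subspace $M\subseteq K^m$. At each place it can be diagonalised in an orthonormal basis of $M\otimes K_\nu$; above $2$ we allow a basis that is orthonormal up to bounded factors. The absolute values $\tau_{1,\nu}\geqslant\tau_{2,\nu}\geqslant\cdots$ of the coefficients will be called the \emph{singular values} of $q$. If $q$ is non-degenerate, the product formula gives
\begin{equation}\label{eq:product}
\prod_\nu\prod_j\tau_{j,\nu}\asymp H(M)^{-2}.
\end{equation}
The first lemma is an adelic form of a bound of Browning and Heath-Brown~\cite{BHB}.

\begin{lemma}\label{lem:conic}
Let $\dim M=3$ and let $q$ be non-degenerate. Suppose that $U$ and the heights of $M$ and $q$ are at most $B^{O(1)}$. Then the number of zeros of $q$ in $\PP(M)$ of height at most $U$ is
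\[
\ll B^\eps\Bigl(1+\frac U{H(M)}\prod_\nu(\tau_{1,\nu}\tau_{2,\nu})^{-1/2}\Bigr).
\]
\end{lemma}

\begin{proof}
Fix $\nu$ and write $q=l_+l_-+\alpha_3y_3^2$ with $l_\pm=\sqrt{\alpha_1}\,y_1\pm\sqrt{-\alpha_2}\,y_2$ and $|\alpha_j|_\nu=\tau_j$. A zero in the unit ball satisfies $|l_\pm|_\nu\ll\tau_2^{1/2}$ and $|l_+l_-|_\nu\ll\tau_3$. If $-\alpha_1\alpha_2$ is not a square in $K_\nu$, then $|l_+|_\nu=|l_-|_\nu\ll\tau_3^{1/2}$. Otherwise we sort the zeros by the size of $l_+$. In both cases the zeros are covered by sets
\[
|l_+|_\nu\leqslant\rho,\qquad|l_-|_\nu\ll\tau_3/\rho,\qquad|y_3|_\nu\ll1,
\]
each of relative volume $\ll\tau_3(\tau_1\tau_2)^{-1/2}$. For $\nu=\fp\nmid2$ the implied constants are $1$, and at most $1+\log_{\N\fp}(\tau_2/\tau_3)$ sets are needed. At each other place $O(\log B)$ sets suffice.

By (M2), \eqref{eq:product} and the divisor bound, the zeros to be counted have representatives in $O(B^\eps)$ bodies of volume $O(\mathcal V)$, where
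\[
\mathcal V=\frac{U^3}{H(M)^3}\prod_\nu(\tau_{1,\nu}\tau_{2,\nu})^{-3/2}.
\]
Choose an odd prime $\fp$ of norm $\asymp B^\eps(1+\mathcal V^{1/3})$ with $\tau_{1,\fp}=\tau_{3,\fp}$. The zeros of $q$ in $\cO_\fp^3$ lie in $\N\fp+1$ lattices of index $\N\fp^3$. Indeed, a zero congruent modulo $\fp$ to a unit multiple of a primitive zero $y$ is orthogonal to $y$ modulo $\fp^2$. The resulting bodies have volume $O(B^{-3\eps})$. By (M1), the rational points of each are collinear in $\PP(M)$, so at most two lie on the conic.
\end{proof}

Given numbers $\psi_\fp$, put $\psi_\fq=\prod_{\fp\mid\fq}\psi_\fp$. The letter $\fq$ always denotes a square-free ideal.

\begin{lemma}\label{lem:sieve}
For $R\geqslant2$,
\[
\Bigl|\prod_{\N\fp\leqslant R}(1+\psi_\fp)-\sum_{\N\fq\leqslant R}\psi_\fq\Bigr|\leqslant\prod_{\N\fp\leqslant R}(1+|\psi_\fp|)\sum_{R<\N\fq\leqslant R^2}|\psi_\fq|.
\]
\end{lemma}

\begin{proof}
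Expand the product. Every ideal of norm greater than $R$ that occurs has a divisor with norm in $(R,R^2]$.
\end{proof}

The last lemma is a uniform version of Ekedahl's sieve~\cite{Eke}.

\begin{lemma}\label{lem:ekedahl}
Let $\cZ$ be a subscheme of affine $m$-space over $\cO_K$, defined by $O(1)$ polynomials of degree $O(1)$ with coefficients of size $B^{O(1)}$. Suppose that its fibre at every prime of norm greater than $T$ has codimension at least $2$. Consider the $y\in\cO_K^m$ such that all conjugates of $y_j$ are at most $Z_j$ in absolute value, where $T\leqslant Z_j\leqslant B^{O(1)}$. The proportion of these $y$ that lie in $\cZ$ modulo some prime of norm greater than $T$ is $O(B^\eps/T)$.
\end{lemma}

\begin{proof}
We use induction on $m$; for $m\leqslant1$ the fibres are empty. The generic fibre also has codimension at least $2$, so two bounded integer combinations of the defining polynomials are coprime over $K$. Taking their resultant if necessary, we find a non-zero $g(y_1,\dots,y_{m-1})$ in the ideal of $\cZ$, of bounded degree and of size $B^{O(1)}$.

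A proportion $O(1/T)$ of the vectors $y'=(y_1,\dots,y_{m-1})$ satisfy $g(y')=0$. For any other $y'$, only the $O(\log B)$ primes dividing $g(y')$ matter. If the line above $y'$ is not contained in $\cZ$ modulo such a prime, then $y_m$ lies in $O(1)$ residue classes, which contain a proportion $O(1/T)$ of its values. Otherwise $y'$ lies modulo that prime in the scheme defined by the coefficients of our polynomials with respect to $y_m$. The induction hypothesis applies to this scheme.
\end{proof}

\section{Upper bounds}\label{sec:upper}

Let $T\geqslant1$. We call a point $x$ of height $O(B)$ \emph{regular} if every non-zero vector in each of the fourteen spaces $L_i(x)$, $L_i(x)^\perp$ has height at least $B^{1/2}/T$.

\begin{proposition}\label{prop:upper}
There are $O(B^{3+\eps})$ points of height $O(B)$ in $X(K)$. The number of these that lie in $X^\circ$ and are not regular is $O(B^{3+\eps}/T)$.
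\end{proposition}

\begin{proof}
The planes contain $O(B^3)$ such points. Fix $i$, and let $1\leqslant A,U\ll B^{1/2}$. We claim that there are $O(B^{2+\eps}AU)$ points $x\in X^\circ(K)$ of height $O(B)$ for which $L_i(x)$ contains a vector $a$ with $H(a)\asymp A$ and $L_i(x)^\perp$ contains a vector $u$ with $H(u)\asymp U$. By (M3) and a dyadic decomposition, this implies both assertions. Since the two families play symmetric roles, we may assume that $A\leqslant U$.

The variety $X$ is defined by $x^{(i)}\wedge x^{(i)}=0$ and an equation $x_i^2=F(x^{(i)})$. The section $X\cap\{x_i=0\}$ is a non-singular quadric line complex. By the classical theory~\cite[Chapter~6]{GH}, the ternary form $F_a=F|_{\Lambda_a}$ is never zero, and it is degenerate precisely when $a$ lies on the Kummer surface, a geometrically integral quartic in $\PP^3$. Let $\sigma_{j,\nu}$ be the singular values of $F_a$. Then $\sigma_{1,\nu}\asymp1$ uniformly in $a$, with $\sigma_{1,\nu}=1$ outside a fixed finite set of places. The point $x$ lies on the quadric surface $X_a$ given by $x_i^2=F_a$ in $\PP(\Lambda_a\oplus Ke_i)$. If $F_a$ has rank $1$, this surface is a union of planes, so this case does not occur.

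\emph{Rank two.} A geometrically integral quartic surface has $O(A^{2+\eps})$ points of height $O(A)$ over $K$, by Paredes and Sasyk~\cite{PS}. For each such $a$ with $F_a$ of rank $2$, the surface $X_a$ is a cone with some vertex $z$. Its lines form a non-singular conic in $\PP(M)$, where $M=z\wedge(\Lambda_a\oplus Ke_i)$. Here $H(M)\asymp A^2H(z)^2$, and the singular values of the conic are comparable to $\|z\|_\nu^{-2}(1,1,\sigma_{2,\nu})$. So \eqref{eq:product} gives $H(z)\ll A^2$, and Lemma~\ref{lem:conic} shows that there are $O(B^\eps(1+U'/A^2))$ lines of height at most $U'$. The line joining $x$ to $z$ has height $O(BA^2)$. By (M3), the cone contains $O(B^{2+\eps})$ points of height $O(B)$. The total is $O(B^{2+\eps}A^2)$.

\emph{Rank three.} There are $O(A^4)$ choices for $a$; fix one. The $u$ for which $F$ is degenerate on $\ell_{a,u}$ are the zeros in $a^\perp$ of the form inverse to $b\mapsto F(a\wedge b)$ on $K^4/Ka$. Its singular values are $\|a\|_\nu^{-2}\sigma_{j,\nu}^{-1}$. By \eqref{eq:heights} and \eqref{eq:product} we have $\prod_\nu\sigma_{2,\nu}\sigma_{3,\nu}\asymp A^{-4}$. Hence Lemma~\ref{lem:conic} gives $O(B^\eps U/A)$ such $u$. Each accounts for $O(B^2/(AU))$ points $x$, by (M3). After summing over $a$ the total is again $O(B^{2+\eps}A^2)$.

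For the other $u$, let $c_\nu$ be the larger singular value of $F$ on $\ell_{a,u}$, and put $c=\prod_\nu c_\nu$. Then $(AU)^{-1}\ll c\ll1$ by \eqref{eq:product}. Lemma~\ref{lem:conic}, applied to $x_i^2-F$ on $\ell_{a,u}\oplus Ke_i$, shows that $u$ accounts for
\begin{equation}\label{eq:oneconic}
O\bigl(B^{1+\eps}(AU)^{-1}c^{-1/2}\bigr)
\end{equation}
points. A ternary form that vanishes on a two-dimensional subspace is degenerate, so $c_\nu\gg\sigma_{3,\nu}$, with constant $1$ at the odd primes. Hence there are $O(B^\eps)$ possibilities for $(c_\nu)$, once the archimedean entries are rounded to powers of $2$. Fix one of them.

Suppose that $F_a$ has norm $O(c_\nu)$ on three lines of $\PP(\Lambda_a\otimes K_\nu)$ whose mutual distances are at least $\rho$. A general line, defined over an unramified extension if necessary, meets them in three points at mutual distances $\gg\rho$, and $F_a$ has norm $\gg1$ on it. Lagrange interpolation gives $\rho^2\ll c_\nu$. Thus $u$ lies in one of two $\nu$-adic discs of radius $O(c_\nu^{1/2})$, where the constant is $1$ outside a fixed finite set of places.

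So the $u$ in question have representatives in $O(B^\eps)$ bodies in $a^\perp\otimes\Ad$. Each has volume $O(cU^3/A)$, and its sections by two-dimensional rational subspaces have volume $O(c^{1/2}U^2)$. By (M1), each contains $O(1+c^{1/2}U^2+cU^3/A)$ projective points. Multiplying by \eqref{eq:oneconic} and summing over $a$ gives $O(B^{1+\eps}A^2U^2)$. As $AU\ll B$, the claim follows.
\end{proof}

\section{Quadratic bundles}\label{sec:bundles}

We work on $\PP^1$ with affine coordinate $t$, and a twist by $\cO(k)$ allows a pole of order $k$ at $t=\infty$. The constructions below make sense over any base on which $2\prod_{i<j}(\theta_i-\theta_j)$ is invertible.

\subsection{Points as bundles}
Let $\cE$ be a vector bundle of rank $5$ with a symmetric form $\ip{\ ,\ }$ taking values in $\cO(1)$, whose determinant has divisor $f=0$. Then $\deg\cE=-1$, and the radical of the fibre $\cE|_{\theta_i}$ is a line. If $r$ is a local section whose value at $\theta_i$ spans this line, then $\ip{r,r}/(t-\theta_i)$ is a unit at $\theta_i$, and its value there depends only on $r(\theta_i)$.

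\begin{definition}
An \emph{$f$-bundle} is such a bundle $\cE$, together with generators $r_i$ of the seven radicals for which this value is $1/f'(\theta_i)$. It is \emph{stable} if $H^0(\cE(-1))=0$ on every geometric fibre, that is, if it has splitting type $\cO^4\oplus\cO(-1)$.
\end{definition}

Let $\cE^\sharp$ be the sheaf generated by $\cE$ and the local sections $r_i/(t-\theta_i)$. The form identifies $\cE^\sharp$ with $\cE^*(1)$. For a section $w$ of a twist of $\cE^\sharp$, let $\res w=(y_1,\dots,y_7)$, where $w-y_ir_i/(t-\theta_i)$ lies in $\cE$ near $\theta_i$.

Let $x\in\hX$. Since $X$ is non-singular, the map $\ip{x,\cdot}:\cO^7\to\cO(1)$ given by \eqref{eq:pencil} is surjective, and its kernel $x^\perp$ has type $\cO^5\oplus\cO(-1)$. Hence $\cE_x=x^\perp/\cO x$, with $r_i=e_i$, is a stable $f$-bundle.

\begin{proposition}\label{prop:moduli}
Let $\cE$ be a stable $f$-bundle. There is a unique $[x]\in X$ with $\cE\cong\cE_x$, and the isomorphism is unique. One has $x=\res J$, where $J$ generates $H^0(\cE^\sharp(-2))$.
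\end{proposition}

\begin{proof}
The bundle $\cE^\sharp(-1)$ has type $\cO^4\oplus\cO(1)$, and $\res$ is injective on its sections because $H^0(\cE(-1))=0$. In particular $x=\res J\neq0$. For a section $w$ of $\cE^\sharp(-1)$ with $\res w=y$, put $\tilde w=(y_i/(t-\theta_i))_i$. For two such sections, $\ip{w,w'}$ is a rational function that vanishes at infinity. Comparing poles gives
\[
\ip{w,w'}=\sum_i\frac{y_iy_i'}{f'(\theta_i)(t-\theta_i)}=\ip{\tilde w,\tilde w'}.
\]
Since $\ip{J,J}=O(t^{-3})$, we find that $Q_1(x)=Q_2(x)=0$. Since $\ip{w,J}=O(t^{-2})$, we find that $\ip{\tilde w,x}=0$. So $\tilde w$ defines a section of $\cE_x^\sharp(-1)$.

The bundle $\cE^\sharp(-1)$ is generated by its sections, subject only to the relation between $J$ and $tJ$. As $t\tilde J-\widetilde{tJ}=x$, the map $w\mapsto\tilde w$ induces an isometry $\cE^\sharp\to\cE_x^\sharp$. It is an isomorphism since the degrees agree, and it preserves residues. Thus $\cE\cong\cE_x$ as $f$-bundles. Uniqueness of the isomorphism follows from the injectivity of $\res$. Finally, for $\cE=\cE_x$ one may take $J=(x_i/(t-\theta_i))_i$ modulo $x$, so the construction recovers $[x]$.
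\end{proof}

\begin{lemma}\label{lem:isotropic}
Let $\cE$ be an $f$-bundle over a field, and let $\cN\subset\cE$ be an isotropic line subbundle.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\cN$ meets none of the radicals, $\cE/\cN^\perp\cong\cN^*(1)$, and $\cR=\cN^\perp/\cN$ has rank $3$ and degree $-2$.
\item Suppose that $\deg\cN=1-e$ with $e\geqslant1$, and that the summands of $\cR$ have degree at most $r$. Then the variety of isotropic line subbundles of degree $1-e$ has dimension at most $\max(3e-2,2e+r)$ at $\cN$.
\item If $\cE$ is stable and $e=1$, this dimension is at most $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
If a local generator $w$ of $\cN$ spanned the radical at $\theta_i$, then $\ip{w,w}$ would have a simple zero there. This gives (i).

The tangent space in (ii) is contained in $H^0(\cR(e-1))$. Let $k_1\geqslant k_2\geqslant k_3$ be the degrees of the summands of $\cR$. Then $k_2\leqslant0$, since otherwise $\cR$ would have a totally isotropic subbundle of rank $2$. Now $h^0(\cR(e-1))=\sum_j\max(k_j+e,0)$. This is $3e-2$ if $k_3+e\geqslant0$, and it is at most $2e+r$ otherwise.

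In (iii), the variety is the base locus of the pencil of quadrics induced on the four-dimensional space $H^0(\cE)$. The subbundle $\cO^4$ is the orthogonal complement of $J$, and $\ip{J,J}\neq0$ by the formula in the last proof. So the general member of the pencil is non-singular. No member is zero, since the form on $\cE$ has rank at least $4$ everywhere. Hence the base locus is a curve.
\end{proof}

\subsection{The parametrisation}\label{sec:param}
Write $v\in K^4$ as $(\xi,\zeta)$ with $\xi,\zeta\in K^2$, and let $G=\mathrm{Sp}_4$ be the group of the symplectic form
\[
\Omega(v,v')=\det(\xi,\zeta')+\det(\zeta,\xi').
\]
It contains $\mathrm{SL}_2$, acting on $\xi$ and $\zeta$ simultaneously, and the elements
\[
n(\alpha):(\xi,\zeta)\mapsto(\xi,\zeta+\alpha\xi)\quad(\alpha\in\mathfrak{sl}_2),\qquad
d_\lambda:(\xi,\zeta)\mapsto(\lambda\xi,\lambda^{-1}\zeta).
\]
Let $\bH$ be the group of polynomial maps $h(t)=m\,n(\alpha_0+t\alpha_1)$ with $m\in\mathrm{SL}_2$ and $\alpha_0,\alpha_1\in\mathfrak{sl}_2$. It acts on tuples $\bv=(v_1,\dots,v_7)$ by $h\bv=(h(\theta_i)v_i)_i$. Let
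\[
\cT=\{(x,\ba):x\in\hX,\ \ba=(a_1,\dots,a_7),\ a_i\in L_i(x)\},
\]
which is a vector bundle of rank $14$ over $\hX$.

\begin{theorem}\label{thm:param}
For a suitable choice of the identifications in \S\ref{sec:pencil}, there are an open set $\cT^\circ\subset\cT$, on which all $a_i\neq0$, and a polynomial map $\pi(\bv)=(x(\bv),\ba(\bv))$ with the following properties. Put $\cU=\{\bv:x(\bv)\neq0\}$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The map $\pi:\cU\to\cT^\circ$ is an $\bH$-torsor.
\item The complement of $\cU$ has codimension at least $2$. So does the complement of $\cT^\circ$ in every geometric fibre of $\cT\to\hX$.
\item $\pi(s\,d_\lambda\bv)=(s^{14}\lambda^4x(\bv),\,s^6\lambda^2\ba(\bv))$.
\item There are isomorphisms of vector bundles on $\cU$,
\[
\iota_i:\Hom(Kv_i,\,v_i^\perp/Kv_i)\longrightarrow\Lambda_{a_i}/Kx^{(i)},
\]
which are invariant under $\bH$, the $d_\lambda$ and the scalars. These act by conjugation on the source and trivially on the target.
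\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: the bundle attached to $\bv$.} Let $\cW$ be the five-dimensional space of matrices
\[
J=\begin{pmatrix}A&bI_2\\ cI_2&-A\end{pmatrix}\qquad(A\in\mathfrak{sl}_2).
\]
These are the traceless self-adjoint endomorphisms for $\Omega$. The square $J^2=bc-\det A$ is a scalar, and conjugation gives the usual isomorphism $\mathrm{PGSp}_4\cong\mathrm{SO}(\cW)$ for this quadratic form. For $v\neq0$, the map $J\mapsto Jv$ has image $v^\perp$. Its kernel $I_v$ is totally isotropic of dimension $2$, and $I_v^\perp=\{J:Jv\in Kv\}$. By transitivity it suffices to check this for the first basis vector, where it is immediate. The map $v\mapsto I_v$ identifies $\PP^3$ with the variety of maximal isotropic subspaces of $\cW$. Note that
\begin{equation}\label{eq:hom}
\cW/I_v^\perp=\Hom(Kv,v^\perp/Kv).
\end{equation}

Let $\cF=\cO(-1)\oplus\cO^3\oplus\cO(1)$ be the orthogonal bundle with components $(b,A,c)$ and form $J^2$. Its automorphisms preserve the filtration by degree. It follows that $\mathrm{SO}(\cF)=(\mathrm{PGL}_2\times\Gm)\ltimes\mathfrak{sl}_2^2$, acting through conjugation by $\bH$ and by the maps $(\xi,\zeta)\mapsto(\xi,s_0\zeta)$. Also $H^1(\mathfrak{so}(\cF))=0$.

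Suppose that all $v_i\neq0$. Let $\cE_\bv\subset\cF(4)$ be the subsheaf defined by $J(\theta_i)v_i=0$ for all $i$, with the form $J^2/f$. Choose $J_i\in\cW$ with $J_iv_i=v_i$, and put $r_i=(t-\theta_i)J_i$. Then $\cE_\bv$ is an $f$-bundle. The sheaf $\cE_\bv^\sharp\subset\cF(4)$ is defined by $J(\theta_i)v_i\in Kv_i$, and $\res J$ is the vector of eigenvalues.

\emph{Step 2: the map $x(\bv)$.} The cohomology of $\cE_\bv^\sharp(-2)$ is computed by the evaluation map
\begin{equation}\label{eq:complex}
H^0(\cF(2))\longrightarrow\bigoplus_i\cW/I_{v_i}^\perp,
\end{equation}
between spaces of dimensions $15$ and $14$. Trivialise $\bigwedge^2(\cW/I_v^\perp)$ by $\delta_v=J'\wedge J''$, where $\Omega(J'v,J''v)=1$. The maximal minors of \eqref{eq:complex} then give an element $J(\bv)$ of its kernel, and we put $x(\bv)=\res J(\bv)$. This is regular outside codimension four, so it is a polynomial map. By Serre duality and Proposition~\ref{prop:moduli}, it is non-zero exactly when $\cE_\bv$ is stable. In that case $\cE_\bv\cong\cE_{x(\bv)}$ canonically.

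Let $(s_0,\dots,s_7)\in\Gm^8$ act by $(\xi_i,\zeta_i)\mapsto s_i(\xi_i,s_0\zeta_i)$. It carries $\delta_{v_i}$ to $s_0s_i^2$ times the generator attached to the image of $v_i$. Its determinant on $H^0(\cF(2))$ is $s_0^2$, since $c$ has four coefficients and $b$ has two. Therefore
\begin{equation}\label{eq:weightx}
x(\bv)\ \text{has weight}\ s_0^5\,s_1^2\cdots s_7^2.
\end{equation}
In particular $x(\bv)=0$ if some $v_i=0$.

If $\cE_\bv$ is not stable, there is a non-zero $J\in H^0(\cF(3))$ with $J(\theta_i)v_i=0$ for all $i$. The polynomial $J^2$ has degree at most $6$ and seven zeros, so it vanishes. Thus $J$ generates an isotropic subbundle $\cN$ of some degree $-k$ with $k\leqslant3$, and the fibre of $\cN$ at $\theta_i$ kills $v_i$ for at least $4+k$ indices. Each index imposes two conditions on $v_i$, because a non-zero isotropic element of $\cW$ has rank $2$. The bundle $\mathcal Hom(\cN,\cN^\perp/\cN)$ is a quotient of $\mathfrak{so}(\cF)$, so it has no $H^1$, and $\cN$ moves in a family of dimension $3k+3$. Hence the complement of $\cU$ has codimension at least $2(4+k)-(3k+3)\geqslant2$.

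\emph{Step 3: flags.} A \emph{flag} on an $f$-bundle $\cE$ is a choice of three-dimensional totally isotropic subspaces $D_i\subset\cE|_{\theta_i}$; each contains $r_i$. Given a flag, let $\cF'(-3)\subset\cE$ be the sheaf of sections that lie in $D_i$ at each $\theta_i$, with the form $\ip{\ ,\ }/f$.

Near $\theta_i$, choose a basis $w_1,w_2,w_1',w_2',r_i$ of $\cE$ in which the $w_j,w_j'$ are hyperbolic pairs at $\theta_i$, and $w_1,w_2,r_i$ span $D_i$. Then $\cF'$ has the basis $w_j,(t-\theta_i)w_j',r_i$. So $\cF'$ is a non-degenerate orthogonal bundle. The vectors $(t-\theta_i)w_j'$ span a maximal isotropic subspace $I_i\subset\cF'|_{\theta_i}$, and $(t-\theta_i)\cE$ consists locally of the sections lying in $I_i$ at $\theta_i$. The vector $f'(\theta_i)r_i$ has length $1$ in $I_i^\perp/I_i\cong\det\cF'|_{\theta_i}$, so it determines an orientation of $\cF'$. Thus flagged $f$-bundles are equivalent to orthogonal bundles $\cF'$ of rank $5$ with seven subspaces $I_i$ and seven orientations.

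The bundle $\cE_\bv$ has the flag given by the image of $f\cF(-3)$. For this flag $\cF'=\cF$ and $I_i=I_{v_i}$. The seven orientations agree, because the orientation of $\cW$ defined by $v$ is constant on the connected variety $\PP^3$.

A flag on $\cE_x$ is a choice, for each $i$, of a maximal isotropic subspace of $K^7/Ke_i$ containing $x^{(i)}$. The variety of pairs $([x],\text{flag})$ has $2^7$ components, according to the families chosen. The irreducible variety $\cU$ maps into one of them. We fix the identifications in \S\ref{sec:pencil} so that this component consists of the flags $(\Lambda_{a_i})$.

On this component the seven orientations agree everywhere, and $h^0(\cF'(-1))$ is odd everywhere, because its parity is locally constant by Mumford's theorem~\cite{Mum}. By Grothendieck's theorem~\cite{Gro}, an orthogonal bundle on $\PP^1$ over an algebraically closed field is determined by its splitting type, which is symmetric under duality. So $\cF'\cong\cF$ if and only if $H^0(\cF'(-2))=0$. Let $\cT^\circ$ be the open set where this holds and all $a_i\neq0$. Since $H^1(\mathfrak{so}(\cF))=0$, the oriented isomorphisms $\cF'\to\cF$ form a torsor. We conclude that
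\begin{equation}\label{eq:torsor}
\cU/\Gm^7\longrightarrow\cT^\circ/\Gm^8\quad\text{is an $\mathrm{SO}(\cF)$-torsor.}
\end{equation}
Multiplication by $f$ identifies $\cW/I_{v_i}^\perp$ with $D_i/Kr_i=\Lambda_{a_i}/Kx^{(i)}$. Together with \eqref{eq:hom}, this defines $\iota_i$. Its invariance follows from the uniqueness in Proposition~\ref{prop:moduli}, and (iv) is proved.

Now fix $x$, and suppose that $H^0(\cF'(-2))\neq0$. Then there is a non-zero $w\in H^0(\cE_x(1))$ with $w(\theta_i)\in D_i$ for all $i$. The cubic $\ip{w,w}$ has seven zeros, so $w$ generates an isotropic subbundle $\cN$, of degree $-1$ or $0$. By Lemma~\ref{lem:isotropic}(i), $\cN$ determines $[a_i]$ whenever $w(\theta_i)\neq0$.

If $\deg\cN=0$, it determines at least six of the $[a_i]$, and it moves in a family of dimension at most $1$. If $\deg\cN=-1$, it determines all seven. In this case the summands of $\cN^\perp/\cN$ have degree at most $1$, since $\cE_x$ has no subbundle of positive degree. So $\cN$ moves in a family of dimension at most $5$, by Lemma~\ref{lem:isotropic}(ii). The loci $a_i=0$ also have codimension $2$, and (ii) follows.

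\emph{Step 4: the maps $a_i(\bv)$.} Since the complement of $\cU$ has codimension at least $2$, the units on $\cU$ are constant. The morphism $[a_i]:\cU\to\PP^3$ is given by a polynomial vector $a_i(\bv)$ with no zero on $\cU$, unique up to a scalar. It is therefore a weight vector for $\Gm^8$. Both $a_i(\bv)$ and $x(\bv)$ are invariant under $\bH$, which has no non-trivial characters.

The Pl\"ucker vector $\Pl(a)$ of $\Lambda_a$ is quadratic in $a$. Comparing two generators of $\bigwedge^3\Lambda_{a_i}$ on $\cU$ gives
\begin{equation}\label{eq:plucker}
\Pl(a_i(\bv))=\kappa_i\,x^{(i)}(\bv)\wedge\iota_i(\delta_{v_i}),\qquad\kappa_i\in K^\times.
\end{equation}
The last factor has weight $(s_0s_i^2)^{-1}$. By \eqref{eq:weightx}, $a_i(\bv)$ has weight $s_0^2\,s_1\cdots s_7/s_i$. Taking $s_0=\lambda^{-2}$ and $s_1=\dots=s_7=s\lambda$ gives (iii).

These eight weights define an isogeny of $\Gm^8$ whose kernel is generated by $(1,-1,\dots,-1)$. This element acts on $\cU$ in the same way as $-1\in\mathrm{SL}_2\subset\bH$. By \eqref{eq:torsor}, $\cU$ is a torsor over $\cT^\circ/\Gm^8$ under $(\bH\rtimes\Gm^8)/\{\pm1\}$. The weights identify the quotient of this group by $\bH$ with the torus acting on $\cT^\circ$. Hence $\pi$ identifies $\cU/\bH$ with $\cT^\circ$, which is (i).
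\end{proof}

Fix a finite set $S$ of places, containing the infinite and the ramified ones. We take it so large that the objects above, and parts (i), (ii) and (iv) of the theorem, extend over the $S$-integers, and that the constants relating them are $S$-units.

\subsection{Integral models}\label{sec:models}
An integral $\bv$ may give an imprimitive $x(\bv)$. We need to know how often a given $x$ arises in this way.

\begin{proposition}\label{prop:models}
Let $\fp\notin S$, and let $x\in\hX(K_\fp)\cap\cO_\fp^7$ be exactly divisible by $\fp^k$. Consider the $\bv$ with $x(\bv)=x$ whose components are primitive vectors of $\cO_\fp^4$. They can be divided into $O_k(\N\fp^{3k-2})$ classes if $k\geqslant1$, and into one class if $k=0$, with the following properties. If $\bv$ and $\bv'$ are in the same class, and $\ba=\ba(\bv)$, $\ba'=\ba(\bv')$, then:
\begin{enumerate}[label=\textup{(\alph*)}]
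\item $[a_i,a_i']_x\in\cO_\fp$;
\item if $a_i'=\mu a_i$, then $\mu\in\cO_\fp^\times$;
\item if $\ba'=\ba$, then $\bv'\in\bH(\cO_\fp)\bv$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call an $f$-bundle over $\cO_\fp$ a \emph{model} if its generic fibre is $\cE_x$. Each $\cE_\bv$ is a model, and we classify the $\bv$ by their models.

The vector $\iota_i(\delta_{v_i})$ is primitive in the exterior square of the self-dual lattice $\cE_\bv|_{\theta_i}/\cO_\fp r_i$. So \eqref{eq:plucker} gives (b). Choose $b_1,b_2$ such that $x^{(i)}\wedge b_1\wedge b_2$ is the standard volume form. Then $\Pl(a)=x^{(i)}\wedge(a\wedge b_1)\wedge(a\wedge b_2)$ for $a\in L_i(x)$, up to a fixed sign. Hence the pairing of $\iota_i(\delta_{v_i})$ with $\iota_i(\delta_{v_i'})$ is a unit times $[a_i,a_i']_x^2$, which gives (a). In (c) we have $\bv'=h\bv$ with $h\in\bH(K_\fp)$. Conjugation by $h$ carries one model and its flag to the other, so it preserves $\cF$ over $\cO_\fp$. Therefore $h\in\bH(\cO_\fp)$.

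It remains to count models. Let $\varpi$ be a uniformiser, and write $x=\varpi^kx_0$. For a model $\cE$, let $J_0$ generate $H^0(\cE^\sharp(-2))$ and let $l$ be the length of $H^1(\cE^\sharp(-2))$. Then $\varpi^lJ_0$ generates the determinant of the cohomology of $\cE^\sharp(-2)$. Define the \emph{level} $j\geqslant0$ of $\cE$ by $\res(\varpi^lJ_0)\in\cO_\fp^\times\varpi^jx_0$. The definition of $x(\bv)$ through \eqref{eq:complex} shows that $\cE_\bv$ has level $k$. By Proposition~\ref{prop:moduli}, the only stable model is $\cE_{x_0}$, and it has level $0$.

Suppose that the reduction $\bar\cE$ is not stable. Choose a summand $\cN\subset\bar\cE$ of largest degree $e\geqslant1$. It is isotropic, as $1-2e<0$. The summands of $\cR=\cN^\perp/\cN\subset\bar\cE/\cN$ have degree at most $e$. Let $\cK$ be the kernel of the surjection $\cE\to\cN^*(1)$. Locally, lift a generator of $\cN$ to a section $w$ with $\ip{w,w}\equiv0\bmod\varpi^2$, and put $\cE'=\cK+\cO\,\varpi^{-1}w$. The lifts are unique up to units and $\varpi\cK$, so these sheaves glue to a model $\cE'$, the neighbour of $\cE$ along $\cN$.

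We have $\cE/\cK\cong\cN^*(1)$ and $\cE'/\cK\cong\cN$, while $\res$ identifies both $\cE^\sharp/\cE$ and $\cE'^\sharp/\cE'$ with $\cO_\fp^7$. So the level drops by the difference of the Euler characteristics of $\cN$ and $\cN^*(1)$, which is $2e-1$. Repeating the construction, we reach $\cE_{x_0}$ after steps $e_1,\dots,e_r$ with $\sum_j(2e_j-1)=k$.

Each step can be reversed. The image of $\varpi\cE$ in $\bar\cE'$ is an isotropic subbundle $\cN'$ of degree $1-e$, with $\cN'^\perp/\cN'\cong\cR$, and $\cE$ is the neighbour of $\cE'$ along $\cN'$. The summands of $\bar\cE'$ have degree at most $e$, so $\cN'$ lies on an intersection of quadrics in a projective space of dimension $O_e(1)$. By Lemma~\ref{lem:isotropic}(ii), there are $O_e(\N\fp^{3e})$ choices for $\cN'$ once $\cE'$ is given. Now $3e\leqslant3(2e-1)$ always, and $3e\leqslant3(2e-1)-2$ if $e\geqslant2$. If $e=1$ and $\cE'=\cE_{x_0}$, there are only $O(\N\fp)$ choices, by Lemma~\ref{lem:isotropic}(iii). So the step leaving $\cE_{x_0}$ always saves $\N\fp^2$, and there are $O_k(\N\fp^{3k-2})$ models of level $k\geqslant1$.
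\end{proof}

\section{Equidistribution}\label{sec:equi}

Write $[G]=G(\Ad)/G(K)$ and $[\bH]=\bH(\Ad)/\bH(K)$. Both have Tamagawa measure $1$. A function on $[G]$ has \emph{level} $\fn$ if it is invariant under the principal congruence subgroup of level $\fn$ in $G(\widehat\cO_K)$. By strong approximation it is then a function on $G(V)/\Gamma(\fn)$. Let $\|F\|_k$ be the largest supremum of its derivatives of order at most $k$ under left translation by $G(V)$.

We use the uniform decay of matrix coefficients of $\mathrm{Sp}_4(\mathbb R)$ and $\mathrm{Sp}_4(\mathbb C)$; see Oh~\cite{Oh}. By strong approximation, a function invariant under one simple factor of $G(V)$ is constant. So there are $\kappa_0>0$ and $k$ such that
\begin{equation}\label{eq:mixing}
\int_{[G]}F(gy)F'(y)\,dy=\int F\int F'+O\bigl(|g|^{-\kappa_0}\|F\|_k\|F'\|_k\bigr)
\end{equation}
uniformly in the level. Here $g\in G(V)$, and $|g|$ is the largest of its operator norms. In this section $\kappa>0$, $k$ and $C$ denote constants depending only on $K$.

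\begin{proposition}\label{prop:equi}
If $F_1,\dots,F_7$ have level $\fn$ and $\lambda\geqslant1$, then
\[
\int_{[\bH]}\prod_{i=1}^7F_i\bigl(d_\lambda^{-1}h(\theta_i)\bigr)\,dh=\prod_{i=1}^7\int_{[G]}F_i+O\Bigl(\lambda^{-\kappa}\N\fn^{C}\prod_{i=1}^7\|F_i\|_k\Bigr).
\]
\end{proposition}

\begin{proof}
We first prove the same estimate, by induction on $r\leqslant7$, for
\[
I_r=\int_{\mathfrak{sl}_2(\Ad/K)^2}\prod_{i=1}^rF_i\bigl(d_\lambda^{-1}n(\alpha_0+\theta_i\alpha_1)\bigr)\,d\alpha_0\,d\alpha_1.
\]
We may assume that $\|F_i\|_k\leqslant1$. The group of all $n(\alpha)$ is the expanding horospherical subgroup of $d_\lambda^{-1}$. So the case $r=1$ is the effective equidistribution of expanding horospheres, which follows from \eqref{eq:mixing} by the thickening argument of Kleinbock and Margulis~\cite[Proposition~2.4.8]{KM}. The dependence on $\fn$ is polynomial, because $\Gamma(\fn)$ has index $\N\fn^{O(1)}$ and the injectivity radius along the orbit is bounded below independently of $\fn$.

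Let $r\geqslant2$. By the case $r-1$ we may assume that $\int F_r=0$. For $\beta\in\mathfrak{sl}_2(V)$, translate $\alpha_0+t\alpha_1$ by $\lambda^{-2}(t-\theta_1)\beta$. This leaves $F_1$ unchanged, and replaces $F_i$ by $F_i^\beta(y)=F_i(n((\theta_i-\theta_1)\beta)y)$. Average over $\beta$ in a ball of radius $M\geqslant1$, and remove $F_1$ by Cauchy's inequality. The case $r-1$, applied to the functions $F_i^\beta\overline{F_i^{\beta'}}$ with $2\leqslant i\leqslant r$, gives
\[
|I_r|^2\ll\mathbb E_{\beta,\beta'}\Bigl|\int_{[G]}F_r^\beta\,\overline{F_r^{\beta'}}\Bigr|+\lambda^{-\kappa}(M\N\fn)^{C}.
\]
Since $\theta_r\neq\theta_1$, the first term is bounded by a negative power of $M$, by \eqref{eq:mixing}. Taking $M$ to be a small power of $\lambda$ completes the induction.

Finally write $h=m\,n(\alpha_0+t\alpha_1)$. We may take $m$ in a fundamental domain contained in $\mathrm{SL}_2(V)\times\mathrm{SL}_2(\widehat\cO_K)$, in which the set $|m_\infty|>M$ has measure bounded by a negative power of $M$. For the remaining $m$ we apply the estimate for $I_7$ to the functions $F_i(m\,\cdot)$, noting that $m$ commutes with $d_\lambda$. Again we take $M$ to be a small power of $\lambda$.
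\end{proof}

For $g\in[G]$ put $\mu(g)=\min\|gw\|$, the minimum being over $w\in K^4\setminus\{0\}$. Siegel's mean value theorem for $G$, in Weil's form~\cite{Wei}, states that
\[
\int_{[G]}\sum_{w\neq0}\varphi(gw)\,dg=\int_{\Ad^4}\varphi.
\]
It implies that the set $\{\mu(g)<y\}$ has measure $O(y^4)$. By Minkowski's second theorem, a fixed compact set contains $O(\mu(g)^{-3})$ of the vectors $gw$. Hence the integral of this number over $\{\mu(g)<y\}$ is $O(y)$.

Let $Y,Z\geqslant1$. By convolution we obtain a function $0\leqslant\chi\leqslant1$ of level $\cO_K$, with $\|\chi\|_k\ll1$, which equals $1$ when $\mu(g)\geqslant1/Y$ and vanishes unless $\mu(g)\gg1/Y$. For a function $\varphi$ on $\Ad^{28}$ put
\begin{equation}\label{eq:I}
I(\varphi)=\int_{[\bH]}\prod_i\chi(g_i)\sum_{\bv\in(K^4\setminus\{0\})^7}\varphi(Zg_1v_1,\dots,Zg_7v_7)\,dh,\qquad g_i=d_\lambda^{-1}h(\theta_i).
\end{equation}
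Let $I_G(\varphi)$ be the integral of the same expression over $(g_1,\dots,g_7)\in[G]^7$.

\begin{corollary}\label{cor:equi}
Let $\varphi$ be supported in a fixed compact set.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\varphi=\varphi_\infty\varphi_f$, where $\varphi_\infty$ is a fixed smooth function and $\varphi_f$ is $O(1)$ and periodic modulo $\fn$, then
\[
I(\varphi)=I_G(\varphi)+O\bigl(\lambda^{-\kappa}(YZ\N\fn)^C\bigr).
\]
\item We have $|I_G(\varphi)|\leqslant Z^{-28d}\int|\varphi|$, and
\[
I_G(\varphi)=Z^{-28d}\int\varphi+O\Bigl(Y^{-1/2}\Bigl(\int|\varphi|^2\Bigr)^{1/2}\Bigr).
\]
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), split $\varphi_f$ into $O(\N\fn^{28})$ residue classes, and write $\varphi_\infty$ as a Fourier integral multiplied by a fixed product of seven bump functions. This reduces us to products $\varphi=\prod_i\varphi_i(v_i)$. The functions $F_i(g)=\chi(g)\sum_{w\neq0}\varphi_i(Zgw)$ have level dividing a fixed multiple of $\fn$. Their norms $\|F_i\|_k$ are polynomial in $Y$, $Z$ and the Fourier variable. So Proposition~\ref{prop:equi} applies.

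For (ii), Siegel's theorem gives $Z^{-28d}\int\varphi$ when the factors $\chi$ are omitted. Apply Cauchy's inequality to the sum over $\bv$ and the integral over the set where some $\mu(g_i)<1/Y$. By the remarks above, one factor is $O(Y^{-1/2})$, and by Siegel's theorem the other is at most $(\int|\varphi|^2)^{1/2}$.
\end{proof}

\section{The counting argument}\label{sec:count}

\subsection{Lifting the weight}
To prove Theorem~\ref{thm:adelic} we may assume, after enlarging $S$, that $\Phi=\Phi_S\prod_{\fp\notin S}\mathbf 1_{\hX(\cO_\fp)}$ with $\Phi_S\geqslant0$. The form $\omega$ and the area forms $[\ ,\ ]_x$ give a gauge form on $\cT$. Its product with the invariant form on $\bH$ is a gauge form on $\cU$, and hence a constant multiple of $d\bv$. So the Tamagawa measures are compatible.

The map $x:\cU(K_\nu)\to\hX(K_\nu)$ is a surjective submersion, by Theorem~\ref{thm:param} and the vanishing of $H^1(K_\nu,\bH)$. We can therefore choose a test function $\phi_S\geqslant0$ on $\prod_{\nu\in S}\cU(K_\nu)$ whose integral along the fibres is $\Phi_S$. For $\fp\notin S$, the fibre of $\cU(\cO_\fp)$ above $x\in\hX(\cO_\fp)$ has volume
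\[
\rho_\fp(x)=1+O(\N\fp^{-2}),
\]
by Theorem~\ref{thm:param}(ii), and this depends only on $x$ modulo $\fp$. Put $\phi_\fp(\bv)=\mathbf 1_{\cU(\cO_\fp)}(\bv)/\rho_\fp(x(\bv))$, and
\[
\phi=\phi_S\prod_{\fp\notin S}\phi_\fp,\qquad\Psi(\pi(\bv))=\int_{\bH(\Ad)}\phi(h\bv)\,dh.
\]
These functions are bounded, with compact support in $\cU(\Ad)$ and $\cT^\circ(\Ad)$ respectively. They satisfy
\begin{equation}\label{eq:integrals}
\int\Psi(x,\ba)\,d\ba=\Phi(x),\qquad\int_{\Ad^{28}}\phi=\int_{\hX(\Ad)}\Phi.
\end{equation}

Let $\delta>0$ be sufficiently small in terms of $K$, let $P$ be large, and put
\[
T=B^\delta,\qquad Z=T^6,\qquad Y=Z^{58d},\qquad R=Y^2,\qquad\lambda=P^{1/4}Z^{7/2}.
\]
Write $\Psi_P(x,\ba)=\Psi(x/P,\,\ba/(ZP^{1/2}))$. By Theorem~\ref{thm:param}(iii), $\Psi_P(\pi(\bv))=\Psi(\pi(Zd_\lambda^{-1}\bv))$. Conjugation by $d_\lambda$ multiplies $\alpha_0$ and $\alpha_1$ by $\lambda^{-2}$. Hence
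\begin{equation}\label{eq:unfold}
\Psi_P(\pi(\bv))=\lambda^{12d}\int_{\bH(\Ad)}\phi(Zd_\lambda^{-1}h\bv)\,dh,\qquad\lambda^{12d}=B^3Z^{42d}.
\end{equation}
Since $H^1(K,\bH)$ is trivial, $\cU(K)/\bH(K)=\cT^\circ(K)$. So, apart from the factors $\chi$, the quantity $\lambda^{12d}I(\phi)$ unfolds to the sum of $\Psi_P$ over $\cT^\circ(K)$. We shall evaluate it in two ways.

\subsection{The sum over the fibres}
\begin{lemma}\label{lem:fibre}
Let $x\in\hX(K)$. Then $\sum_\ba\Psi_P(x,\ba)\ll Z^{14d}$. If $x$ is regular, then
\[
\sum_\ba\Psi_P(x,\ba)=Z^{14d}\bigl(\Phi(x/P)+O(B^\eps/T)\bigr).
\]
\end{lemma}

\begin{proof}
We may assume that $x/P$ lies in the projection of the support of $\Psi$, so that $H(x)\asymp B$. The $a_i$ that occur lie in a body of volume $O(Z^{2d})$ in $L_i(x)\otimes\Ad$. If they span $L_i(x)$, there are $O(Z^{2d})$ of them by (M1). If they are proportional, their ratios lie in a fixed compact set of ideles, so there are $O(1)$. This proves the first bound.

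Now let $x$ be regular. For a fixed $S$-unit $N\in\cO_K$, the $a_i$ lie in the lattice $L_i(x)\cap N^{-1}\cO_K^4$, of covolume $\asymp B$. Its two minima over $K$ have product $\asymp P$, and by regularity both are $O(P^{1/2}T^{1/d})$. On the product of these lattices, the factor of $\Psi$ at $\fp\notin S$ is $1+\psi_\fp(\ba)$. Here $\psi_\fp$ is periodic modulo $\fp$ and has mean zero. It equals $-1$ if $(x,\ba)\notin\cT^\circ$ modulo $\fp$, and it is $O(\N\fp^{-2})$ otherwise. By Theorem~\ref{thm:param}(ii), the mean of $|\psi_\fp|$ is $O(\N\fp^{-2})$.

Take coordinates with respect to vectors realising the minima; these generate a sublattice of bounded index. Lemma~\ref{lem:ekedahl} then shows that omitting the factors with $\N\fp>T$ changes the sum by $O(Z^{14d}B^\eps/T)$.

To the remaining factors apply Lemma~\ref{lem:sieve}, with $T$ in place of $R$. Every term has $(x,\ba)\in\cT^\circ(K)$, so the primes with $\psi_\fp=-1$ divide a non-zero integer of size $B^{O(1)}$. Thus $\prod_\fp(1+|\psi_\fp|)\ll B^\eps$. For $\N\fq\leqslant T^2$, the conditions at $\fq$ and at the finite places of $S$ are periodic under a lattice whose minima are $O(P^{1/2}T^{3/d})=O(P^{1/2}Z^{1/2})$. The archimedean weight is smooth on the scale $P^{1/2}Z$. So Poisson summation replaces each sum by the corresponding adelic integral, with a negligible error. By \eqref{eq:integrals}, the terms with $\N\fq\leqslant T$ give $Z^{14d}\Phi(x/P)$, and the others give $O(Z^{14d}B^\eps/T)$.
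\end{proof}

\begin{lemma}\label{lem:cusp}
Let $\bv\in\cU(K)$ and $h\in\bH(\Ad)$ satisfy $\phi(Zd_\lambda^{-1}h\bv)\neq0$. Put $(x,\ba)=\pi(\bv)$ and $g_i=d_\lambda^{-1}h(\theta_i)$. Then $\prod_i\chi(g_i)$ equals $1$ if $x$ is regular, and $0$ if $x$ lies on a plane.
\end{lemma}

\begin{proof}
The point $Zd_\lambda^{-1}h\bv$ lies in a fixed compact subset of $\cU(\Ad)$. Therefore
\[
\|g_iv_i\|\asymp Z^{-d},\qquad H(x)\asymp B,\qquad H(a_i)\asymp Z^dB^{1/2},
\]
and at this point $\iota_i$ changes adelic norms by bounded factors.

Let $w\in v_i^\perp\setminus Kv_i$. The image under $\iota_i$ of the map $v_i\mapsto w$ spans $\ell_{a_i,u}/Kx^{(i)}$ for some $u\in L_i(x)^\perp$, and every $u$ arises in this way. The invariance of $\iota_i$ gives
\[
\frac{\|g_iv_i\wedge g_iw\|}{\|g_iv_i\|^2}\asymp\frac{H(\ell_{a_i,u})}{H(x)}.
\]
By \eqref{eq:heights} this says that
\begin{equation}\label{eq:wedge}
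\|g_iv_i\wedge g_iw\|\asymp Z^{-d}B^{-1/2}H(u).
\end{equation}

Suppose that $x$ is regular. Then \eqref{eq:wedge} gives $\|g_iw\|\gg1/T$ for $w\in v_i^\perp\setminus Kv_i$. For $w\notin v_i^\perp$, the product formula applied to $\Omega(v_i,w)$ gives $\|g_iw\|\gg Z^d$. Hence $\mu(g_i)\gg Z^{-d}$ and $\chi(g_i)=1$.

Suppose that $x$ lies on a plane. The image of the plane in $K^7/Ke_1$ is a maximal isotropic subspace, so $L_1(x)$ or $L_1(x)^\perp$ contains a vector of height $O(1)$. In the first case this vector and $a_1$ span $L_1(x)$, which gives the contradiction $B\ll Z^dB^{1/2}$. In the second case \eqref{eq:wedge} and Minkowski's theorem give $\mu(g_1)\ll B^{-1/4}$, so that $\chi(g_1)=0$.
\end{proof}

Each projective point has $O(1)$ representatives $x$ with $x/P$ in a given compact subset of $\hX(\Ad)$. So \eqref{eq:unfold}, Lemmas~\ref{lem:fibre} and~\ref{lem:cusp}, and Proposition~\ref{prop:upper} together give
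\begin{equation}\label{eq:first}
\lambda^{12d}I(\phi)=Z^{14d}\bigl(N_\Phi(P)+O(B^{3+\eps}/T)\bigr).
\end{equation}

\subsection{The main term}
Let $\phi^R$ be obtained from $\phi$ by replacing $\phi_\fp$ with the indicator function of $\cO_\fp^{28}$ whenever $\N\fp>R$.

\begin{lemma}\label{lem:main}
We have $I(\phi^R)=Z^{-28d}\bigl(\int\Phi+O(1/T)\bigr)$.
\end{lemma}

\begin{proof}
For $\fp\notin S$ write $\phi_\fp=1+\psi_\fp$ on $\cO_\fp^{28}$. Then $\psi_\fp$ is periodic modulo $\fp$. It equals $-1$ when $\fp\mid x(\bv)$, and it is $O(\N\fp^{-2})$ otherwise. By Theorem~\ref{thm:param}(ii), $\int|\psi_\fp|\ll\N\fp^{-2}$. Put
\[
\varphi_1=\phi_S\sum_{\N\fq\leqslant R}\psi_\fq,\qquad\varphi_2=\phi_S\sum_{R<\N\fq\leqslant R^2}|\psi_\fq|,
\]
where $\fq$ is coprime to $S$ and both functions are supported on vectors integral outside $S$. In every term of \eqref{eq:I} the vector $x(\bv)$ is non-zero and of size $O(P)$. So $\prod_\fp(1+|\psi_\fp|)\ll B^\eps$, and Lemma~\ref{lem:sieve} gives
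\[
I(\phi^R)=I(\varphi_1)+O(B^\eps I(\varphi_2)).
\]
By Corollary~\ref{cor:equi}(i), applied to each $\fq$, we may replace $I$ by $I_G$ on the right. The error is $O(\lambda^{-\kappa}R^{O(1)})$, which is $O(Z^{-30d})$ if $\delta$ is small enough. Finally,
\[
\int\varphi_1=\int\phi+O(R^{-1/2}),\qquad\int\varphi_2\ll R^{-1/2},\qquad\int|\varphi_1|^2\ll\prod_\fp\int(1+|\psi_\fp|)^2\ll1.
\]
The lemma follows from Corollary~\ref{cor:equi}(ii) and \eqref{eq:integrals}, since $Y^{-1/2}=Z^{-29d}$.
\end{proof}

\subsection{The large primes}
\begin{lemma}\label{lem:large}
We have $I(\phi)=I(\phi^R)+O(Z^{-28d}/T)$.
\end{lemma}

\begin{proof}
For a term of $I(\phi^R)$, let $\fg$ be the part prime to $S$ of the ideal generated by the coordinates of $x(\bv)$. All prime factors of $\fg$ have norm greater than $R$, and $\N\fg\ll B$. So $\fg$ has $O(1)$ prime factors, counted with multiplicity. If $\fg=\cO_K$, then $\phi=\phi^R(1+O(1/R))$ on this term, which is acceptable by Lemma~\ref{lem:main}. Otherwise $\phi$ vanishes. Let $E$ be the contribution to $I(\phi^R)$ of the terms with $\fg\neq\cO_K$.

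In each such term, the components of $h\bv$ are primitive at every $\fp\notin S$. For $\N\fp\leqslant R$ this is because $\fp\nmid x(\bv)$. For $\N\fp>R$, an imprimitive component would give $\mu(g_i)\ll1/R$ and hence $\chi(g_i)=0$.

We now drop the factors $\chi$ and unfold as in \eqref{eq:unfold}. This bounds $\lambda^{12d}E$ by a constant times a weighted count of the points $(x,\ba)\in\cT^\circ(K)$ with $\fg\neq\cO_K$ that satisfy the conditions imposed by $\Psi_P$ at $S$. The weight is the product, over $\fp\notin S$, of the number of $\bH(\cO_\fp)$-orbits of tuples with primitive components above $(x,\ba)$.

Fix $x$, and fix a class as in Proposition~\ref{prop:models} at every $\fp\notin S$. By part (c), each $\ba$ is now counted at most once. By part (a), the numbers $[a_i,a_i']_x$ formed from any two admissible tuples lie in a fixed fractional ideal, and their conjugates are $O(Z^2)$. If the admissible $a_i$ span $L_i(x)$, each is determined by its pairings with two of them, so there are $O(Z^{4d})$. If not, there are $O(1)$ by part (b). Hence there are $O(Z^{28d})$ tuples $\ba$.

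For given $\fg$ we have $H(x)\ll B/\N\fg$, and each projective point gives $O(1)$ vectors $x$. By Proposition~\ref{prop:upper} there are $O(B^{3+\eps}\N\fg^{-3})$ choices for $x$. By Proposition~\ref{prop:models} there are $O(\N\fg^3\prod_{\fp\mid\fg}\N\fp^{-2})$ choices for the classes. Since the exponents in $\fg$ are bounded,
\[
\lambda^{12d}E\ll Z^{28d}B^{3+\eps}\sum_{\N\fq>R}\N\fq^{-2}\ll\frac{Z^{28d}B^{3+\eps}}R.
\]
As $\lambda^{12d}=B^3Z^{42d}$ and $R=Z^{116d}$, the lemma follows.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:adelic}]
Lemmas~\ref{lem:main} and~\ref{lem:large} give
\[
\lambda^{12d}I(\phi)=Z^{14d}B^3\Bigl(\int\Phi+O(1/T)\Bigr).
\]
Comparing this with \eqref{eq:first}, we obtain $N_\Phi(P)=B^3\int\Phi+O(B^{3-\delta+\eps})$. So we may take $\eta=\delta/2$.
\end{proof}

Fix $\Phi_f$ and a compact subset of $\hX(V)$. For each $P$, the error term divided by $B^{3-\eta}$ is a continuous linear functional on the Fr\'echet space of smooth functions $\Phi_\infty$ supported in that set. By the uniform boundedness principle, there is therefore $k$ such that
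\begin{equation}\label{eq:uniform}
N_\Phi(P)=B^3\int\Phi+O\bigl(\|\Phi_\infty\|_{C^k}B^{3-\eta}\bigr).
\end{equation}
Trivially this remains true for $P\gg1$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Sort the vectors $x$ by the ideal $\fg$ generated by their coordinates; only $\N\fg\ll B$ can occur. Write $\fg=\gamma\mathfrak c$, where $\mathfrak c$ belongs to a fixed set of representatives of the ideal classes. By the unit theorem we may assume that all conjugates of $\gamma$ have size $\asymp\N\fg^{1/d}$.

Apply \eqref{eq:uniform} to the vectors $x/\gamma$, with $P/\N\fg^{1/d}$ in place of $P$. The archimedean weights form a bounded family, and there are finitely many $\Phi_f$. The errors add up to $O(\sum_\fg(B/\N\fg)^{3-\eta})=O(B^{3-\eta})$. The main term for $\fg$ is $O((B/\N\fg)^3)$, so the sum of the main terms can be extended to all $\fg$ at a cost $O(B)$. It then equals $B^3$ times the product of the local integrals of $W$ and of the indicator functions of the $\cO_\fp^7$. Since $\dim\hX=5$, the Tamagawa normalisation contributes the factor $(2^{r_2}/\sqrt{D_K})^5$.

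The local densities are $1+O(\N\fp^{-2})$, by the construction of $\phi_\fp$ and Theorem~\ref{thm:param}(ii). They are positive because $\hX$ is non-singular and has rational points.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:manin}]
Let $k'$ be a finite extension over which $X$ is split. The set of $x\in\hX(\Ad)$ with $\frac14\leqslant\|x\|\leqslant2$ is compact modulo $K^\times$. So there is a test function $\Phi_0\geqslant0$ with $\sum_{\gamma\in K^\times}\Phi_0(\gamma x)=1$ on this set. If $\rho$ is smooth and supported in $[\frac14,2]$, and $\Phi(x)=\Phi_0(x)\rho(\|x\|)$, then
\[
N_\Phi(P)=\sum_{x\in X^\circ(K)}\rho(H(x)/B).
\]
Apply \eqref{eq:uniform} to upper and lower approximations $\rho$ of the indicator function of $(\frac12,1]$, with transition intervals of length $B^{-\eta'}$, where $\eta'=\eta/(k+1)$. Summing over dyadic ranges gives the asymptotic formula, with $c_K$ equal to the Tamagawa volume of $\{x\in\hX(\Ad):\|x\|\leqslant1\}/K^\times$. As $\hX$ is the universal torsor of $X$, this is Peyre's constant; see~\cite{Pey,Sal}.
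\end{proof}

\begin{thebibliography}{99}

\bibitem{Bir} B.~J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. London Ser. A \textbf{265} (1962), 245--263.

\bibitem{BV} E. Bombieri and J. Vaaler, \emph{On Siegel's lemma}, Invent. Math. \textbf{73} (1983), 11--32.

\bibitem{BHB} T.~D. Browning and D.~R. Heath-Brown, \emph{Counting rational points on hypersurfaces}, J. Reine Angew. Math. \textbf{584} (2005), 83--115.

\bibitem{Cas} C. Casagrande, \emph{Rank $2$ quasiparabolic vector bundles on $\PP^1$ and the variety of linear subspaces contained in two odd-dimensional quadrics}, Math. Z. \textbf{280} (2015), 981--988.

\bibitem{DR} U.~V. Desale and S. Ramanan, \emph{Classification of vector bundles of rank $2$ on hyperelliptic curves}, Invent. Math. \textbf{38} (1976), 161--185.

\bibitem{Eke} T. Ekedahl, \emph{An infinite version of the Chinese remainder theorem}, Comment. Math. Univ. St. Pauli \textbf{40} (1991), 53--59.

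\bibitem{GH} P. Griffiths and J. Harris, \emph{Principles of algebraic geometry}, Wiley, 1978.

\bibitem{Gro} A. Grothendieck, \emph{Sur la classification des fibr\'es holomorphes sur la sph\`ere de Riemann}, Amer. J. Math. \textbf{79} (1957), 121--138.

\bibitem{KY} W. Kim and K. Yeon, \emph{On systems of quadratic forms in many variables}, arXiv:2611.40098.

\bibitem{KM} D.~Y. Kleinbock and G.~A. Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. Ser. 2 \textbf{171} (1996), 141--172.

\bibitem{Lan} S.~G. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. \textbf{101} (1975), 88--110.

\bibitem{LRV} J. Li, S.~L. Rydin Myerson and P. Vishe, \emph{A two-dimensional delta symbol method and its application to pairs of quadratic forms}, arXiv:2411.11355.

\bibitem{Mol} E.~A. Molla, \emph{Pairs of quadrics in eleven variables over number fields}, arXiv:2611.03085.

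\bibitem{Mum} D. Mumford, \emph{Theta characteristics of an algebraic curve}, Ann. Sci. \'Ecole Norm. Sup. \textbf{4} (1971), 181--192.

\bibitem{Mun} R. Munshi, \emph{Pairs of quadrics in $11$ variables}, Compos. Math. \textbf{151} (2015), 1189--1214.

\bibitem{Oh} H. Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. \textbf{113} (2002), 133--192.

\bibitem{PS} M. Paredes and R. Sasyk, \emph{Uniform bounds for the number of rational points on varieties over global fields}, Algebra Number Theory \textbf{16} (2022), 1941--2000.

\bibitem{Pey} E. Peyre, \emph{Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano}, Duke Math. J. \textbf{79} (1995), 101--218.

\bibitem{Ram} S. Ramanan, \emph{Orthogonal and spin bundles over hyperelliptic curves}, Proc. Indian Acad. Sci. Math. Sci. \textbf{90} (1981), 151--166.

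\bibitem{Rei} M. Reid, \emph{The complete intersection of two or more quadrics}, Ph.D. thesis, Cambridge, 1972.

\bibitem{Sal} P. Salberger, \emph{Tamagawa measures on universal torsors and points of bounded height on Fano varieties}, Ast\'erisque \textbf{251} (1998), 91--258.

\bibitem{Ski} C.~M. Skinner, \emph{Forms over number fields and weak approximation}, Compositio Math. \textbf{106} (1997), 11--29.

\bibitem{Ven} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. \textbf{172} (2010), 989--1094.

\bibitem{Wei} A. Weil, \emph{Adeles and algebraic groups}, Progr. Math. \textbf{23}, Birkh\"auser, 1982.

\end{thebibliography}

\end{document}
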